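\documentclass[a4paper]{amsart}
\usepackage{amssymb,esint}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\er}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ai}{a_{\mathrm i}}
\newcommand{\df}{\mathfrak d}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divo}{div}
\DeclareMathOperator{\supp}{supp}

\title[The optimal range for double phase functionals]{The optimal range of exponents for\\ general functionals with double phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
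We consider functionals $w\mapsto\int F(x,w,Dw)\,dx$ modelled on
$$
w\mapsto\int b(x,w)\left(|Dw|^p+a(x)|Dw|^q\right)dx\,,\qquad 1<p<q\,,\quad 0\le a(\cdot)\in C^{0,\alpha}\,.
$$
We prove that all local minimizers of all such functionals have a locally H\"older continuous gradient if and only if
$$
q\le p+\alpha\max\Big\{1,\frac{p-1}{n-1}\Big\}\qquad\mbox{and}\qquad (n-1-p)\,q\le (n-1+\alpha)\,p\,.
$$
The second inequality is the exact condition for local boundedness. We also find the exact conditions for minimizers that are a priori in $L^s$ or in $C^{0,\gamma}$. In particular, the interpolative bound $q<p+\alpha/(1-\gamma)$ cannot, in general, be extended to the case of equality.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}
In this paper we determine the exponents for which minimizers of functionals with double phase are regular. The model is
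\begin{equation}\label{model}
\mathcal P(w,\Omega):=\int_\Omega H(x,Dw)\,dx\,,\qquad H(x,z):=|z|^p+a(x)|z|^q\,.
\end{equation}
Throughout, $\Omega\subset\er^n$ is a bounded open set, $n\ge2$, competitors are scalar, and
$$
1<p<q\,,\qquad 0\le a(\cdot)\in C^{0,\alpha}(\Omega)\,,\qquad \alpha\in(0,1]\,.
$$
This functional goes back to Zhikov \cite{Z} and has $(p,q)$-growth in the sense of Marcellini \cite{M}. Following the work of Colombo \& Mingione \cite{CM1,CM2}, Baroni, Colombo \& Mingione \cite[Theorem 1.1]{BCM} proved that the gradient of a local minimizer $u$ is locally H\"older continuous, for a large class of functionals controlled by $\mathcal P$, provided that
\begin{equation}\label{old1}
q\le p+\frac{\alpha p}{n}
\end{equation}
or that
\begin{equation}\label{old2}
u\in L^\infty(\Omega)\qquad\mbox{and}\qquad q\le p+\alpha\,.
\end{equation}
For integrands that do not depend on $w$ they reached the same conclusion when
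\begin{equation}\label{old3}
u\in C^{0,\gamma}(\Omega)\qquad\mbox{and}\qquad q<p+\frac{\alpha}{1-\gamma}\,,\qquad\gamma\in(0,1)\,,
\end{equation}
see \cite[Theorem 1.3]{BCM}. The counterexamples in \cite{ELM,FMM} require $p<n<n+\alpha<q$, so they match \eqref{old1} only when $p$ is close to $n$. Later, Balci, Diening \& Surnachev \cite{BDS1,BDS2} used fractal constructions to obtain Lavrentiev gaps and irregular minimizers of $\mathcal P$ whenever
\begin{equation}\label{bds}
q>p+\alpha\max\Big\{1,\frac{p-1}{n-1}\Big\}\,.
\end{equation}

Two results have narrowed the gap between \eqref{old1} and \eqref{bds}. Hirsch \& Sch\"affner \cite{HS} proved local boundedness for functionals with $(p,q)$-growth when $1/p-1/q\le1/(n-1)$; under this restriction the first condition in \eqref{old2} can be dropped. For $p>n$, H\"ast\"o \& Ok \cite{HO2} have recently excluded the Lavrentiev phenomenon for $q\le p+\alpha(p-1)/(n-1)$. They also proved that minimizers are H\"older continuous with exponent
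\begin{equation}\label{gammastar}
\gamma_*:=\frac{p-n}{p-1}\,,
\end{equation}
and deduced gradient regularity from \eqref{old3}. This last step needs the strict inequality $q<p+\alpha(p-1)/(n-1)$ and an integrand independent of $w$. Thus, for $p>n$, the borderline case and the general functionals of \cite{BCM} were not covered. For $p<n-1$ it remained to decide when the boundedness in \eqref{old2} is automatic. We settle all of these points.

We work in the setting of \cite{BCM}, that is, with
\begin{equation}\label{funF}
\mathcal F(w,\Omega):=\int_\Omega F(x,w,Dw)\,dx\,,
\end{equation}
where $F\colon\Omega\times\er\times\er^n\to\er$ is a Carath\'eodory function such that, for some $0<\nu\le L$,
\begin{equation}\label{growth}
\nu H(x,z)\le F(x,v,z)\le LH(x,z)\,.
\end{equation}
\begin{definition}\label{defmin}
A function $u\in W^{1,1}_{\loc}(\Omega)$ with $H(\cdot,Du)\in L^1(\Omega)$ is a local minimizer of $\mathcal F$ if $\mathcal F(u,\supp\varphi)\le\mathcal F(u+\varphi,\supp\varphi)$ for every $\varphi\in W^{1,1}(\Omega)$ with compact support in $\Omega$.
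\end{definition}
For gradient regularity we also assume that $F$ is continuous, that $F(x,v,\cdot)\in C^2(\er^n\setminus\{0\})$ and that
\begin{equation}\label{assF}
\left\{
\begin{array}{c}
|\partial F(x,v,z)||z|+|\partial^2F(x,v,z)||z|^2\le LH(x,z)\\[5pt]
\nu\left(|z|^{p-2}+a(x)|z|^{q-2}\right)|\xi|^2\le\langle\partial^2F(x,v,z)\xi,\xi\rangle\\[5pt]
|\partial F(x_1,v,z)-\partial F(x_2,v,z)||z|\le L\omega(|x_1-x_2|)\left[H(x_1,z)+H(x_2,z)\right]\\[2pt]
\hspace{4cm}+L|a(x_1)-a(x_2)||z|^q\\[5pt]
|F(x,v_1,z)-F(x,v_2,z)|\le L\omega(|v_1-v_2|)H(x,z)
\end{array}\right.
\end{equation}
for all admissible arguments with $z\neq0$. Here $\partial$ denotes differentiation in $z$, and $\omega(t):=\min\{t^\beta,1\}$ for some $\beta\in(0,1]$. These conditions hold for $\mathcal P$, and for $F=b(x,v)H(x,z)$ when $b$ is H\"older continuous and lies between two positive constants. In general $\mathcal F$ has no Euler--Lagrange equation. The critical exponent turns out to be
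\begin{equation}\label{qstar}
q_*:=p+\begin{cases}
\displaystyle\min\Big\{\alpha,\frac{p(p+\alpha)}{n-1-p}\Big\}&\mbox{if }p<n-1\\[9pt]
\alpha&\mbox{if }n-1\le p\le n\\[3pt]
\displaystyle\alpha\,\frac{p-1}{n-1}&\mbox{if }p>n\,.
\end{cases}
\end{equation}

\begin{theorem}[Maximal regularity in the optimal range]\label{main1}\mbox{}
\begin{itemize}
\item[(i)] Assume \eqref{growth}, \eqref{assF} and $q\le q_*$. There is $\beta_0\in(0,1)$, depending only on $n,p,q,\nu,L,\alpha,\beta$, such that every local minimizer $u$ of $\mathcal F$ satisfies $Du\in C^{0,\beta_0}_{\loc}(\Omega;\er^n)$.
\item[(ii)] If $q>q_*$, there are a domain $\Omega$, a coefficient $0\le a\in C^{0,\alpha}(\Omega)$ and a local minimizer of $\mathcal P$ that is not locally Lipschitz continuous.
\end{itemize}
\end{theorem}

Nothing is assumed on $u$ beyond Definition \ref{defmin}. The range in (i) is strictly larger than \eqref{old1} unless $p=n$. Part (ii) is contained in \cite[Theorem 1]{BDS2} when \eqref{bds} holds. Its new content is a second obstruction, which acts for $q_*<q\le p+\alpha$ and is described by the next theorem.

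\begin{theorem}[Local boundedness]\label{main2}
Let $s\in[1,\infty)$ and consider the condition
\begin{equation}\label{bs}
p\ge n-1\qquad\mbox{or}\qquad q\le p+\frac{p+\alpha}{n-1}\,\max\Big\{s,\frac{(n-1)p}{n-1-p}\Big\}\,.
\end{equation}
\begin{itemize}
\item[(i)] If \eqref{growth} and \eqref{bs} hold, every local minimizer $u\in L^s_{\loc}(\Omega)$ of $\mathcal F$ is locally bounded.
\item[(ii)] If \eqref{bs} fails, there are a cylinder $\Omega$, a coefficient $0\le a\in C^{0,\alpha}(\Omega)$ and a local minimizer $u\in L^s(\Omega)$ of $\mathcal P$ that is essentially unbounded near every point of the axis of $\Omega$.
\end{itemize}
\end{theorem}

For $s=1$ there is no a priori assumption, and \eqref{bs} reads $(n-1-p)q\le(n-1+\alpha)p$. Formally setting $\alpha=0$ gives the condition of \cite{HS}.

\begin{remark}
Boundedness can be removed from \eqref{old2}, for all $q\le p+\alpha$, exactly when $n\le1+2p+p^2/\alpha$. For example, local minimizers of $\int(|Dw|^2+a(x)|Dw|^3)\,dx$ with $a(\cdot)$ Lipschitz are always regular if $n\le9$, and may be unbounded if $n\ge10$.
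\end{remark}

\begin{remark}
Ok \cite{Ok} obtained regularity of minimizers in $L^s$ for $q\le p+\alpha s/(n+s)$. For $p\le n$, Theorem \ref{main2} and the results under \eqref{old2} give regularity whenever $q\le p+\alpha$ and \eqref{bs} hold. Both conditions are necessary, by Theorem \ref{main2} and by the bounded example in Section \ref{homsec}.
\end{remark}

Finally we turn to \eqref{old3}. H\"ast\"o \& Ok \cite{HO1} allowed equality there when the H\"older seminorm of $u$ vanishes on small balls, and recorded the general case of equality as an open problem. The answer is negative, unless regularity already follows from Theorem \ref{main1}.

\begin{theorem}[The interpolative bound is optimal]\label{main3}
Let $\gamma\in(0,1)$.
\begin{itemize}
\item[(i)] Assume \eqref{growth}, \eqref{assF} and $q<p+\alpha/(1-\gamma)$. Then every local minimizer $u\in C^{0,\gamma}_{\loc}(\Omega)$ of $\mathcal F$ satisfies $Du\in C^{0,\beta_0}_{\loc}(\Omega;\er^n)$, with $\beta_0$ as in Theorem \ref{main1}.
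\item[(ii)] If $q\ge p+\alpha/(1-\gamma)$ and \eqref{bds} holds, there are $0\le a\in C^{0,\alpha}(B_1)$ and a local minimizer $u\in C^{0,\gamma}(B_1)$ of $\mathcal P$ that is not Lipschitz continuous near the origin.
\end{itemize}
\end{theorem}

If neither hypothesis on $q$ holds, then $p>n$ and $q\le q_*$, so Theorem \ref{main1} applies. Part (i) extends \cite[Theorem 1.3]{BCM} to integrands depending on $w$.

Let us describe the proofs. For Theorem \ref{main2} we use cut-off functions adapted to the minimizer, in order to work on spheres. This device is due to Bella \& Sch\"affner \cite{BS} and is the basis of \cite{HS}. What we add is a weighted Sobolev inequality in which the H\"older continuity of $a(\cdot)$ replaces the dimension $n-1$ by $n-1+\alpha$ (Section \ref{boundsec}). In Section \ref{critsec} we show, for arbitrary $q$, that a continuous minimizer is regular near a point as soon as $R^\alpha(R^{-1}\osc_{B_R}u)^{q-p}$ is small at one small scale. This is a pointwise relative of the results in \cite{BCM,HO1}. As in those papers we blow up and compare with a frozen functional, but we need no higher integrability.

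The case $p>n$ rests on the energy of $u$ between two levels. Acting on the range of $u$ is also the idea behind \cite{HO2}, and for equations the bound of this energy by the distance between the levels is a classical truncation estimate \cite{BG}. In Section \ref{levelsec} we obtain it without an equation, by halving the interval of levels repeatedly. The resulting $C^{0,\gamma_*}$-estimate is not enough when $q=q_*$, as Theorem \ref{main3} warns. In Section \ref{bordersec} we therefore run the halving argument in the opposite direction. It shows that each annulus around $x_0$ on which $u$ oscillates at the critical rate carries a definite amount of flux through the level set $\{u=u(x_0)\}$. Since the total flux is finite, there are only finitely many such annuli. The counterexamples are in Section \ref{exsec}.

\section{Notation and preliminaries}
We write $B_r(x_0)$, or $B_r$, for open balls and $S_r:=\partial B_r$. Balls in the same formula are concentric unless stated otherwise. Averages are denoted by $\fint$, oscillations are essential oscillations, $[a]_{0,\alpha}$ is the H\"older seminorm of $a(\cdot)$ and $\ai(B):=\min_{\bar B}a$. Constants $c$ depend at most on $n,p,q,\nu,L$. Constants $C$ may also depend on $\alpha,\beta,s$, on $a(\cdot)$, on $u$ and on a ball fixed at the start of a proof, but never on running radii, levels or indices.

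Local minimizers belong to $W^{1,p}_{\loc}(\Omega)$. If $u$ is one, then $\pm u+k$ is a local minimizer of a functional satisfying the same assumptions. Under \eqref{growth} and \eqref{assF} the function $F(x,v,\cdot)$ is convex, of class $C^1$, and vanishes at the origin. Hence
\begin{equation}\label{coerc}
\nu H(x,z)\le\langle\partial F(x,v,z),z\rangle\le LH(x,z)\,.
\end{equation}

We recall two consequences of minimality that only use \eqref{growth}. Let $B_\varrho\subset B_\sigma\Subset\Omega$, let $\eta$ be Lipschitz with $\chi_{B_\varrho}\le\eta\le\chi_{B_\sigma}$, and let $w=(u-k)_\pm$. Comparing $u$ with $u\mp\eta w$ gives
\begin{equation}\label{precacc}
\int_{B_\varrho}H(x,Dw)\,dx\le c\int_{B_\sigma\setminus B_\varrho}H(x,Dw)\,dx+c\int_{B_\sigma}H(x,wD\eta)\,dx\,.
\end{equation}
Next, if $u$ is continuous and $B\Subset\Omega$ is a ball, then
\begin{equation}\label{maxp}
\max_{\bar B}u=\max_{\partial B}u\,,\qquad\min_{\bar B}u=\min_{\partial B}u\,.
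\end{equation}
Indeed, for $k>\max_{\partial B}u$, replacing $u$ by $\min\{u,k\}$ in $B$ shows that $D(u-k)_+=0$ in $B$.

The following iteration facts are \cite[Lemmas 6.1 and 7.1]{G}.
\begin{lemma}\label{iter}
\textup{(a)} Let $Z\ge0$ be bounded on $[\varrho,\sigma]$ and suppose that
$$Z(\varrho_1)\le K[Z(\sigma_1)-Z(\varrho_1)]+A(\sigma_1-\varrho_1)^{-N}$$
whenever $\varrho\le\varrho_1<\sigma_1\le\sigma$. Then $Z(\varrho)\le K'A(\sigma-\varrho)^{-N}$, where $K'$ depends only on $K$ and $N$.

\textup{(b)} If $0\le Y_{j+1}\le K^{j+1}Y_j^{1+\kappa}$ with $K>1$, $\kappa>0$, and if $Y_0$ is small enough in terms of $K$ and $\kappa$, then $Y_j\le Y_0$ for all $j$ and $Y_j\to0$.
\end{lemma}

We use two published regularity results. The first is \cite[Theorem 3.2]{BCM}; see also \cite[Section 10]{CM1}.
\begin{theorem}\label{cont}
If \eqref{growth} holds and $q\le p+\alpha$, then locally bounded local minimizers of $\mathcal F$ are locally H\"older continuous.
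\end{theorem}

The second concerns autonomous integrands. For $\mu\in[0,1]$ let
$$H_0(z):=\mu|z|^p+(1-\mu)|z|^q\,,$$
and let $G_0\in C^1(\er^n)\cap C^2(\er^n\setminus\{0\})$ satisfy
\begin{equation}\label{ass0}
\begin{gathered}
\nu H_0\le G_0\le LH_0\,,\qquad|\partial G_0(z)||z|+|\partial^2G_0(z)||z|^2\le LH_0(z)\,,\\
\langle\partial^2G_0(z)\xi,\xi\rangle\ge\nu H_0(z)|z|^{-2}|\xi|^2\,.
\end{gathered}
\end{equation}
\begin{theorem}\label{frozen}
Let $\varrho\in[1/2,1]$ and $g\in C^2(\bar B_\varrho)$. Among the Lipschitz functions equal to $g$ on $S_\varrho$, the integral $\int_{B_\varrho}G_0(Dw)\,dx$ has a unique minimizer $h$, and
$$\min g\le h\le\max g\,,\qquad\|Dh\|_{L^\infty(B_\varrho)}\le c\|g\|_{C^2(\bar B_\varrho)}\,.$$
Moreover, if $\int_{B_\varrho}H_0(Dh)\,dx\le M$, then
$$\|Dh\|_{L^\infty(B_{1/4})}+[Dh]_{0,\beta_*;B_{1/4}}\le c(M)\,,$$
where $\beta_*\in(0,1)$ depends only on $n,p,q,\nu,L$. No constant depends on $\mu$.
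\end{theorem}
The first part is the Hilbert--Haar theorem \cite[Chapter 1]{G}. It applies because $|x-y|^2=2\langle y,y-x\rangle$ for $x,y\in S_\varrho(0)$, so that $g$ satisfies the bounded slope condition with constant $c\|g\|_{C^2}$. The second part is Lieberman's interior estimate \cite[Lemma 5.1]{Lieb}.

\section{Local boundedness}\label{boundsec}
In this section we prove Theorem \ref{main2}(i). We set
$$d:=n-1\,,\qquad t_0:=\max\Big\{1,\frac{qd}{d+\alpha}\Big\}\,.$$
Passing to $u(x_0+Rx)/R$, we may assume that $B_1\equiv B_1(0)\Subset\Omega$. It then suffices to bound $u$ from above in $B_{1/2}$.

\begin{lemma}[Weighted inequality on spheres]\label{sphere}
Let $r\in[1/2,1]$, $\eps\in(0,1/2]$ and $f\in W^{1,1}(S_r)$. Then
$$
\int_{S_r}a|f|^q\,d\mathcal H^d\le C\eps^q\int_{S_r}a|Df|^q\,d\mathcal H^d+C\eps^{-\alpha}\|f\|^q_{L^{t_0}(S_r)}\,,
$$
where $C$ depends only on $n,q,\alpha$ and $A:=1+\|a\|_{L^\infty}+[a]_{0,\alpha}$.
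\end{lemma}
\begin{proof}
For $x\in S_r$ with $a(x)>0$ put $\varrho(x):=\eps(a(x)/2A)^{1/\alpha}\le\eps$. Then $|a-a(x)|\le a(x)/2$ on the cap $S_r\cap B_{\varrho(x)}(x)$. By Besicovitch's theorem, countably many such caps $\Sigma_i$, with centres $x_i$ and radii $\varrho_i$, cover $S_r\cap\{a>0\}$ with overlap bounded in terms of $n$. The inequalities of Poincar\'e and H\"older give
$$
\int_{\Sigma_i}|f|^q\,d\mathcal H^d\le C\varrho_i^q\int_{\Sigma_i}|Df|^q\,d\mathcal H^d+C\varrho_i^{d-dq/t_0}\|f\|^q_{L^{t_0}(\Sigma_i)}\,.
$$
We multiply by $a(x_i)=2A\eps^{-\alpha}\varrho_i^\alpha$ and use $\alpha+d-dq/t_0\ge0$ to get
$$
\int_{\Sigma_i}a|f|^q\,d\mathcal H^d\le C\eps^q\int_{\Sigma_i}a|Df|^q\,d\mathcal H^d+C\eps^{-\alpha}\|f\|^q_{L^{t_0}(\Sigma_i)}\,.
$$
Since $q\ge t_0$, summing over $i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}\textup{(i)}]
\emph{Step 1: Choice of the exponents.} If $(d-p)q\le(d+\alpha)p$, which is always the case for $p\ge d$, we set $m:=0$ and $t:=t_0$. Otherwise we define $m$ and $t$ by
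$$
m+p=\frac{(q-p)(d-p)}{p+\alpha}\,,\qquad t=\frac{d(q-p)}{p+\alpha}=\frac{d(m+p)}{d-p}\,.
$$
In this second case $m>0$ and $t>dp/(d-p)$, so \eqref{bs} gives $m+p<t\le s$. In both cases
\begin{equation}\label{exps}
t=\frac{t_0(m+q)}{q}\qquad\mbox{and}\qquad W^{1,p}(S_r)\hookrightarrow L^{\frac{tp}{m+p}}(S_r)\,,
\end{equation}
uniformly for $r\in[1/2,1]$. For $k\ge0$ and $\sigma\in[1/2,1]$ we write $w:=(u-k)_+$, $W_k:=w^{1+m/p}$ and
$$
J(k,\sigma):=\int_{B_\sigma}\left(W_k^p+|DW_k|^p\right)dx\,,\qquad N(k,\sigma):=\int_{1/2}^\sigma\|w\|_{L^t(S_r)}^{m+p}\,dr\,.
$$
Both are non-increasing in $k$. By \eqref{exps},
\begin{equation}\label{NJ}
N(k,\sigma)\le CJ(k,\sigma)\qquad\mbox{whenever }W_k\in W^{1,p}(B_\sigma)\,.
\end{equation}
Moreover $N(k,1)$ and $\|W_k\|_{L^p(B_1)}$ are finite. For $m=0$ this follows from $u\in W^{1,p}(B_1)$, and for $m>0$ from $u\in L^t(B_1)$ and $m+p<t$.

\emph{Step 2: A Caccioppoli inequality.} Let $1/2\le\varrho\le\varrho_1<\sigma_1\le\sigma\le1$ and $\eps:=\sigma_1-\varrho_1$. For $T>0$ put $w_T:=\min\{w,T\}$ and
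$$Z(r):=\int_{B_r}w_T^mH(x,Dw)\,dx<\infty\,,$$
with $w_T^0:=1$. For every Lipschitz $\eta$ with $\chi_{B_{\varrho_1}}\le\eta\le\chi_{B_{\sigma_1}}$ we have
\begin{equation}\label{weighted}
Z(\varrho_1)\le c[Z(\sigma_1)-Z(\varrho_1)]+c\int_{B_{\sigma_1}}w_T^mH(x,wD\eta)\,dx\,.
\end{equation}
For $m=0$ this is \eqref{precacc}. For $m>0$, write \eqref{precacc} at the level $k+l$, multiply by $ml^{m-1}$ and integrate over $l\in(0,T)$.

By Chebyshev's inequality the set
$$
E:=\left\{r\in(\varrho_1,\sigma_1)\colon\|w\|_{L^t(S_r)}^{m+p}\le2N(k,\sigma)/\eps\right\}
$$
has measure at least $\eps/2$. We choose $\eta(x):=|E\cap(|x|,\infty)|/|E|$, so that $|D\eta(x)|\le2\eps^{-1}\chi_E(|x|)$. The function $f:=w_T^{m/q}w$ is a Lipschitz function of $u$, so it lies in $W^{1,1}(S_r)$ for a.e.\ $r$. By \eqref{exps} it satisfies
$$|Df|^q\le Cw_T^m|Dw|^q\,,\qquad\|f\|^q_{L^{t_0}(S_r)}\le\|w\|_{L^t(S_r)}^{m+q}\,.$$
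We apply Lemma \ref{sphere} to $f$ for a.e.\ $r\in E$. With $\kappa:=(m+q)/(m+p)>1$ this gives
\begin{align*}
\int_{B_{\sigma_1}}w_T^mH(x,wD\eta)\,dx&\le\frac C{\eps^p}\int_{B_\sigma}W_k^p\,dx+\frac C{\eps^q}\int_E\int_{S_r}af^q\,d\mathcal H^d\,dr\\
&\le\frac C{\eps^p}\int_{B_\sigma}W_k^p\,dx+C[Z(\sigma_1)-Z(\varrho_1)]+\frac{C\,N(k,\sigma)^\kappa}{\eps^{q+\alpha+\kappa}}\,.
\end{align*}
We insert this in \eqref{weighted}, use Lemma \ref{iter}(a), and let $T\to\infty$. It follows that $W_k\in W^{1,p}(B_\varrho)$ and
\begin{equation}\label{caccJ}
J(k,\varrho)\le\frac{C}{(\sigma-\varrho)^{q+\alpha+\kappa}}\left[\int_{B_\sigma}W_k^p\,dx+N(k,\sigma)^\kappa\right].
\end{equation}

\emph{Step 3: Iteration.} Let $k_j:=k_0+1-2^{-j}$, $\varrho_j:=1/2+2^{-j-2}$ and $J_j:=J(k_j,\varrho_j)$. Then $|B_{\varrho_j}\cap\{u>k_{j+1}\}|\le2^{(j+1)(m+p)}J_j$. H\"older's inequality and the embedding $W^{1,p}\hookrightarrow L^{pn/(n-1)}$ therefore give
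$$\int_{B_{\varrho_j}}W_{k_{j+1}}^p\,dx\le C2^{j(m+p)}J_j^{1+1/n}\,.$$
Together with \eqref{NJ} and \eqref{caccJ} this yields $J_{j+1}\le C^{j+1}(J_j^{1+1/n}+J_j^\kappa)$, with $C$ independent of $k_0$. Since $J(0,3/4)<\infty$, dominated convergence shows that $J_0\to0$ as $k_0\to\infty$. For $k_0$ large, the iteration in Lemma \ref{iter}(b) gives $J_j\to0$. Hence $u\le k_0+1$ a.e.\ in $B_{1/2}$.
\end{proof}

\section{Blow-up and a regularity criterion}\label{critsec}
In this section and in the next two, $u$ is a local minimizer of $\mathcal F$ under \eqref{growth} and \eqref{assF}. Here we put no upper bound on $q$. For a ball $B_R\Subset\Omega$ and $\lambda>0$ we define the defect
$$
\df(B_R,\lambda):=R^\beta+(\lambda R)^\beta+[a]_{0,\alpha}R^\alpha\min\Big\{\lambda^{q-p},\frac1{\ai(B_R)}\Big\}\,,
$$
where $1/0:=\infty$. The two entries of the minimum correspond to the $p$-phase and to the $(p,q)$-phase of \cite{CM1,BCM}. We also set $\vartheta:=1/[(q+1)(2q+1)]$.

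\begin{lemma}[Blow-up]\label{blow}
Assume that $\osc_{B_R}u\le\lambda R$ and $\df:=\df(B_R,\lambda)\le16^{-2q-1}$.
\begin{itemize}
\item[(a)] There is an affine function $\ell$ such that, for all $\tau\in(0,1/4]$,
$$\fint_{B_{\tau R}}|u-\ell|\,dx\le c\lambda R\left(\tau^{1+\beta_*}+\tau^{-n}\df^{\vartheta}\right).$$
\item[(b)] There is $c_1\equiv c_1(n,p,q,\nu,L)$ with the following property. For every $\tau\in(0,1/8]$ there is a positive $\df_\tau\equiv\df_\tau(n,p,q,\nu,L,\tau)\le16^{-2q-1}$ such that $\df\le\df_\tau$ implies $\osc_{B_{\tau R}}u\le c_1\tau\lambda R$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: Rescaling.} Let $x_1$ be the centre of $B_R$ and let $x_B\in\bar B_R$ satisfy $a(x_B)=\ai(B_R)$. Put $\bar u:=\inf_{B_R}u$, $\Theta:=H(x_B,\lambda e_1)=\lambda^p+a(x_B)\lambda^q$ and $\mu:=\lambda^p/\Theta$. For $x\in B_1$ define
$$
v(x):=\frac{u(x_1+Rx)-\bar u}{\lambda R}\,,\qquad G(x,l,z):=\frac{F(x_1+Rx,\bar u+\lambda Rl,\lambda z)}{\Theta}\,,
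$$
$$
\bar H(x,z):=\frac{H(x_1+Rx,\lambda z)}{\Theta}\,,\qquad G_0(z):=\frac{F(x_B,\bar u,\lambda z)}{\Theta}\,.
$$
Then $0\le v\le1$, the function $v$ is a local minimizer of $\int G(x,w,Dw)\,dx$, and $\nu\bar H\le G\le L\bar H$. The integrand $G_0$ satisfies \eqref{ass0}. By the definition of $\df$ and by \eqref{assF} we have, for $l\in[0,1]$,
\begin{gather}
|z|-1\le H_0(z)\le\bar H(x,z)\le H_0(z)+2\df|z|^q\,,\label{r1}\\
|G(x,l,z)-G(x,0,z)|\le L\df\bar H(x,z)\,,\label{r2}\\
|G(x,0,z)-G_0(z)|+(1+|z|)|\partial G(x,0,z)-\partial G_0(z)|\le c\df(1+|z|)^q\,.\label{r3}
\end{gather}
Let $w=(v-k)_+$ with $k\ge0$, or $w=(v-k)_-$ with $k\le1$. Then $w\le1$, so the rescaled form of \eqref{precacc} and Lemma \ref{iter}(a) give
\begin{equation}\label{caccv}
\int_{B_\varrho}\bar H(x,Dw)\,dx\le\frac{c\,|B_\sigma\cap\{w>0\}|}{(\sigma-\varrho)^q}\,,\qquad0<\varrho<\sigma<1\,.
\end{equation}
In particular $\int_{B_{7/8}}\bar H(x,Dv)\,dx\le c$.

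\emph{Step 2: The comparison function.} Let $\delta:=\df^{1/(2q+1)}\le1/16$ and $v_\delta:=v*\rho_\delta$, where $\rho_\delta$ is a standard mollifier. Then $0\le v_\delta\le1$, $|Dv_\delta|\le c\delta^{-1}$ and $|D^2v_\delta|\le c\delta^{-2}$ in $B_{7/8}$. By Fubini's theorem there is $\varrho\in[1/2,3/4]$ such that
\begin{equation}\label{goodann}
\int_{B_{\varrho+2\delta}\setminus B_{\varrho-\delta}}\bar H(x,Dv)\,dx\le c\delta\,.
\end{equation}
Let $h$ be given by Theorem \ref{frozen} in $B_\varrho$, with $g=v_\delta$. Then $0\le h\le1$ and $|Dh|\le c\delta^{-2}$. The minimality of $h$ and Jensen's inequality give
\begin{equation}\label{enh}
\int_{B_\varrho}H_0(Dh)\,dx\le c\int_{B_\varrho}H_0(Dv_\delta)\,dx\le c\,.
\end{equation}
Let $\eta$ be a cut-off function with $\chi_{B_\varrho}\le\eta\le\chi_{B_{\varrho+\delta}}$ and $|D\eta|\le1/\delta$. We compare $v$ with the function $\tilde v$ that equals $h$ in $B_\varrho$ and $v+\eta(v_\delta-v)$ elsewhere. On $A:=B_{\varrho+\delta}\setminus B_\varrho$ we have $|D\tilde v|\le|Dv|+|Dv_\delta|+|v_\delta-v|/\delta$. The last two terms are bounded by $c/\delta$, and they are also bounded by averages of translates of $|Dv|$ by vectors of length at most $\delta$. So \eqref{r1}, Jensen's inequality and \eqref{goodann} give
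$$\int_A\bar H(x,D\tilde v)\,dx\le c\delta+c\df\delta^{-q}\,.$$
By the minimality of $v$ and by \eqref{r1}--\eqref{r3}, and since $\df\delta^{-2q}=\delta$, we obtain
\begin{equation}\label{upper}
\int_{B_{\varrho+\delta}}G(x,v,Dv)\,dx\le\int_{B_\varrho}G(x,h,Dh)\,dx+c\delta\le\int_{B_\varrho}G_0(Dh)\,dx+c\delta\,.
\end{equation}

\emph{Step 3: $v$ is close to $h$.} Fix $x\in B_\varrho$ and put $\xi:=Dv_\delta(x)$. The convexity of $G(y,0,\cdot)$ and \eqref{r3} give, for a.e.\ $y\in B_\delta(x)$,
$$
G(y,0,Dv(y))\ge G_0(\xi)+\langle\partial G_0(\xi),Dv(y)-\xi\rangle-c\df\delta^{-q}(1+|Dv(y)|)\,.
$$
We multiply by $\rho_\delta(x-y)$ and integrate in $y$, which removes the linear term. Then we integrate in $x$ and use \eqref{r2} and \eqref{upper}:
$$
\int_{B_\varrho}G_0(Dv_\delta)\,dx\le\int_{B_{\varrho+\delta}}G(y,v,Dv)\,dy+c\delta\le\int_{B_\varrho}G_0(Dh)\,dx+c\delta\,.
$$
Let $t:=p$ if $\mu\ge1/2$ and $t:=q$ otherwise, so that $H_0(z)\ge|z|^t/2$. Since $\int_{B_\varrho}\langle\partial G_0(Dh),Dv_\delta-Dh\rangle\,dx=0$, the ellipticity in \eqref{ass0} yields
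$$
\int_{B_\varrho}(|Dv_\delta|+|Dh|)^{t-2}|Dv_\delta-Dh|^2\,dx\le c\delta\,.
$$
Hence $\|Dv_\delta-Dh\|_{L^1(B_\varrho)}$ is at most $c\delta^{1/t}$ if $t\ge2$. If $t<2$ it is at most $c\delta^{1/2}$, by the Cauchy--Schwarz inequality and \eqref{enh}. Using Poincar\'e's inequality and $\|v-v_\delta\|_{L^1(B_\varrho)}\le c\delta$, we conclude that
\begin{equation}\label{close}
\|v-h\|_{L^1(B_{1/2})}\le c\delta^{1/(q+1)}=c\df^\vartheta\,.
\end{equation}
By \eqref{enh} and Theorem \ref{frozen}, $h$ differs from its first order Taylor polynomial at the origin by at most $c\tau^{1+\beta_*}$ in $B_\tau$. Together with \eqref{close}, this proves (a) after scaling back.

\emph{Step 4: Proof of \textup{(b)}.} By Theorem \ref{frozen}, $|h-h(0)|\le c_2\tau$ in $B_{2\tau}$, with $c_2\equiv c_2(n,p,q,\nu,L)$. Set
$$k_j:=h(0)+(c_2+2-2^{-j})\tau\,,\qquad r_j:=(1+2^{-j})\tau\,,\qquad Y_j:=|B_{r_j}\cap\{v>k_j\}|\,.$$
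By \eqref{close}, $Y_0\le c\df^\vartheta/\tau$. The embedding $W^{1,1}\hookrightarrow L^{n/(n-1)}$, \eqref{r1} and \eqref{caccv} give
$$
2^{-j-1}\tau\,Y_{j+1}^{1-1/n}\le c(\tau)\|(v-k_j)_+\|_{W^{1,1}(B_{r_{j+1}})}\le c(\tau)2^{jq}Y_j\,.
$$
If $\df$ is small in terms of $\tau$, Lemma \ref{iter}(b) shows that $v\le h(0)+(c_2+2)\tau$ in $B_\tau$. The bound from below is symmetric, and (b) follows with $c_1:=2c_2+4$.
\end{proof}

\begin{prop}[Regularity criterion]\label{crit}
There is $\beta_0\in(0,1)$, depending only on $n,p,q,\nu,L,\alpha,\beta$, with the following property. If $u$ is continuous and $x_0\in\Omega$ satisfies
\begin{equation}\label{critcond}
a(x_0)>0\qquad\mbox{or}\qquad\liminf_{R\to0}R^\alpha\Big(\frac1R\osc_{B_R(x_0)}u\Big)^{q-p}=0\,,
\end{equation}
then $u$ is of class $C^{1,\beta_0}$ in a neighbourhood of $x_0$.
\end{prop}
\begin{proof}
Let
$$
\kappa:=\frac{\min\{\alpha,\beta\}}2\,,\qquad m:=\frac{\kappa\vartheta}{n+2}\,,\qquad\eps:=\min\Big\{\frac12,\frac{\alpha}{2(q-p)},\frac{m\beta_*}2\Big\}\,,
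$$
and fix $\tau\in(0,1/8]$ with $c_1\tau\le\tau^{1-\eps}$. By \eqref{critcond} and the continuity of $u$, there is $R<1$ such that $B_R(x_0)\Subset\Omega$ and
$$2^{q-p}\df(B_R(x_0),\lambda)\le\df_\tau\,,\qquad\mbox{where }\lambda:=\max\Big\{1,\frac1R\osc_{B_R(x_0)}u\Big\}\,.$$
Take $x\in B_{R/2}(x_0)$ and put $R_j:=\tau^jR/2$ and $\lambda_j:=2\tau^{-j\eps}\lambda$. Since $\ai$ does not decrease when the ball shrinks, the choice of $\eps$ gives
$$\df(B_{R_j}(x),\lambda_j)\le\tau^{j\kappa}\df_\tau\qquad\mbox{for all }j\ge0\,.$$
We have $\osc_{B_{R_0}(x)}u\le\lambda_0R_0$ and $c_1\tau\lambda_jR_j\le\lambda_{j+1}R_{j+1}$. So Lemma \ref{blow}(b) and induction show that $\osc_{B_{R_j}(x)}u\le\lambda_jR_j$ for all $j$.

For $j$ large we now use Lemma \ref{blow}(a) in $B_{R_j}(x)$, with $R_j^m$ in place of $\tau$. Writing $\varrho_j:=R_j^{1+m}$ and noting that $\kappa\vartheta-mn=2m$, we get
$$
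\inf_{\ell\ \mathrm{affine}}\fint_{B_{\varrho_j}(x)}|u-\ell|\,dy\le CR_j^{1-\eps}\left(R_j^{m(1+\beta_*)}+R_j^{2m}\right)\le C\varrho_j^{1+\beta_0}\,,\qquad\beta_0:=\frac{m\beta_*}{2+2m}\,.
$$
Here $C$ is independent of $x$ and $j$. The radii $\varrho_j$ form a geometric sequence, so the same bound holds for all small radii. Campanato's characterization of $C^{1,\beta_0}$ \cite{Ca} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}\textup{(i)}]
The quantity in \eqref{critcond} is $O(R^{\alpha-(1-\gamma)(q-p)})$, and this exponent is positive. So Proposition \ref{crit} applies at every point.
\end{proof}

\section{Energy between two levels}\label{levelsec}
Let $\zeta\colon\Omega\to[0,1]$ be Lipschitz with compact support. For an interval $I\subset\er$ of finite positive length we define
$$
e_\zeta(I):=\frac1{|I|}\int_{\{u\in I\}}\zeta^q\langle\partial F(x,u,Du),Du\rangle\,dx\,.
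$$
By the coarea formula, this is the mean flux of $\partial F$ through the level sets $\{u=t\}$, $t\in I$, weighted by $\zeta^q$. The endpoints of $I$ play no role, since $Du=0$ a.e.\ on each level set. The next lemma says that the flux is almost independent of the level. It is our substitute for the Euler--Lagrange equation.

\begin{lemma}[Halving]\label{halving}
Let $h:=|I|$, let $I'$ be either half of $I$, and let $\eps\in(0,1/2]$. Then
\begin{align*}
|e_\zeta(I')-e_\zeta(I)|&\le c\eps\,e_\zeta(I)+\frac{ch^\beta}{\eps h}\int_{\{u\in I,\,\zeta>0\}}H(x,Du)\,dx\\
&\qquad+\frac{c}{\eps^{q-1}h}\int_\Omega H(x,hD\zeta)\,dx\,.
\end{align*}
\end{lemma}
\begin{proof}
Let $T(t):=\dist(t,\er\setminus I)$ and $\varphi:=\pm\eps\zeta^qT(u)$. With $z:=Du$ we have $Du+D\varphi=z_1+\xi$, where
$$z_1:=(1\pm\eps\zeta^qT'(u))z\,,\qquad|\xi|\le q\eps\zeta^{q-1}h|D\zeta|\,.$$
We estimate the change of the integrand on $\{\varphi\ne0\}$ in three steps. First, all points of the segment $[z,z_1]$ have length between $|z|/2$ and $3|z|/2$. So Taylor's formula and \eqref{assF}$_1$ give
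$$
F(x,u,z_1)-F(x,u,z)\le\pm\eps\zeta^qT'(u)\langle\partial F(x,u,z),z\rangle+c\eps^2\zeta^qH(x,z)\,.
$$
Second, for $t\in\{p,q\}$ we have $(q-1)t/(t-1)\ge q$, and Young's inequality yields
$$(|z|+|\xi|)^{t-1}|\xi|\le c\eps^2\zeta^q|z|^t+c\eps^{2-q}(h|D\zeta|)^t\,.$$
Again by \eqref{assF}$_1$, it follows that
$$
F(x,u,z_1+\xi)-F(x,u,z_1)\le c\eps^2\zeta^qH(x,z)+c\eps^{2-q}H(x,hD\zeta)\,.
$$
Third, \eqref{assF}$_4$ together with $|\varphi|\le h$ and $\omega\le1$ gives
$$
F(x,u+\varphi,z_1+\xi)-F(x,u,z_1+\xi)\le ch^\beta H(x,z)+c\eps^{2-q}H(x,hD\zeta)\,.
$$
We add the three inequalities and integrate over $\{\varphi\neq0\}$. By minimality the left-hand side has a non-negative integral, for both choices of the sign. Finally, $T'=1$ on the left half of $I$ and $T'=-1$ on the right half, while $e_\zeta(I)$ is the mean of the values of $e_\zeta$ on the two halves. Therefore
$$
\Big|\int_\Omega\zeta^qT'(u)\langle\partial F(x,u,Du),Du\rangle\,dx\Big|=h\,|e_\zeta(I')-e_\zeta(I)|\,.
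$$
Using \eqref{coerc} and dividing by $\eps h$, we obtain the assertion.
\end{proof}

From now on we set
\begin{equation}\label{kappa}
\kappa:=\min\Big\{\frac\beta2,\frac{p-1}{2q}\Big\}\,.
\end{equation}

\begin{lemma}[The flux is bounded]\label{flux}
If $B_{2r}\Subset\Omega$, there is $M<\infty$ such that
$$
\int_{B_r\cap\{u\in I\}}H(x,Du)\,dx\le M|I|\qquad\mbox{for every interval }I\subset\er\,.
$$
\end{lemma}
\begin{proof}
Let $r_j:=(1+2^{-\kappa j})r$ and
$$
X_j:=\sup_{|I|=2^{-j}}2^j\int_{B_{r_j}\cap\{u\in I\}}\langle\partial F(x,u,Du),Du\rangle\,dx\,.
$$
By \eqref{coerc} each $X_j$ is finite. We apply Lemma \ref{halving} with $h=2^{-j}$, $\eps=2^{-\kappa j-1}$ and a function $\zeta$ such that $\chi_{B_{r_{j+1}}}\le\zeta\le\chi_{B_{r_j}}$ and $|D\zeta|\le C2^{\kappa j}$. Then $H(x,hD\zeta)\le C2^{\kappa qj-pj}$. Every interval of length $2^{-j-1}$ is a half of one of length $2^{-j}$, so
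\begin{align*}
X_{j+1}&\le\left(1+c2^{-\kappa j}+c2^{(\kappa-\beta)j}\right)X_j+C2^{[\kappa(2q-1)-(p-1)]j}\\
&\le(1+c2^{-\kappa j})X_j+C2^{-\kappa j}\,,
\end{align*}
where we used \eqref{kappa}. Hence $\sup_jX_j<\infty$. By \eqref{coerc} this proves the claim for $|I|\le1$. For $|I|>1$ it follows from $H(\cdot,Du)\in L^1(\Omega)$.
\end{proof}

\begin{remark}
Let $p>n$ and $B_\varrho(x)\subset B_r$. Morrey's inequality and Lemma \ref{flux}, with $I=u(B_\varrho(x))$, give $|I|^p\le cM\varrho^{p-n}|I|$. Thus $u\in C^{0,\gamma_*}_{\loc}(\Omega)$ for every $q$. This extends the H\"older estimate of \cite{HO2} to the functionals \eqref{funF}. We shall not use it, as we need the stronger decay proved next.
\end{remark}

\section{The borderline case and Theorem \ref{main1}}\label{bordersec}
For $p>n$ minimizers are continuous, and $q\le q_*$ is equivalent to
\begin{equation}\label{balance}
(1-\gamma_*)(q-p)\le\alpha\,.
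\end{equation}

\begin{lemma}[Decay at the zeros of $a$]\label{decay}
Assume $p>n$ and \eqref{balance}. If $a(x_0)=0$ and $R_k:=4^{-k}$, then
$$\lim_{k\to\infty}R_k^{-\gamma_*}\osc_{B_{R_k}(x_0)}u=0\,.$$
\end{lemma}
\begin{proof}
We may assume that $x_0=0$ and $u(0)=0$. Since the argument also applies to $-u$, it suffices to prove that
\begin{equation}\label{goal}
R_k^{-\gamma_*}\max_{\bar B_{R_k}}u\to0\,.
\end{equation}
Fix $r\le1$ with $B_{2r}\Subset\Omega$, let $M$ be as in Lemma \ref{flux}, and consider only those $k$ for which $2R_k\le r$.

\emph{Step 1: The flux through the zero level is summable.} Let $A_k:=\{3R_k/4<|x|<3R_k/2\}$. Choose $\zeta_k$ with $\zeta_k=1$ on $A_k$, $\zeta_k=0$ outside $\{R_k/2<|x|<2R_k\}$ and $|D\zeta_k|\le4/R_k$. Define
$$e_{k,j}:=e_{\zeta_k}([0,2^{-j}])\,,\qquad\phi_k:=\liminf_{j\to\infty}e_{k,j}\,.$$
The sets $\{\zeta_k>0\}$ are pairwise disjoint, so $\sum_ke_{k,j}\le LM$ for every $j$, by \eqref{coerc} and Lemma \ref{flux}. Fatou's lemma gives $\sum_k\phi_k\le LM$. In particular
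\begin{equation}\label{sigmak}
\sigma_k:=\phi_k+R_k^{\beta\gamma_*}\to0\,.
\end{equation}

\emph{Step 2: From the zero level to nearby levels.} Fix $k$ and write $R:=R_k$. On $B_{2R}$ we have $a\le CR^\alpha$. If $0<h\le R^{\gamma_*}$, then \eqref{balance} shows that $a\,(h|D\zeta_k|)^{q-p}\le C$. Hence
$$
\frac1h\int_\Omega H(x,hD\zeta_k)\,dx\le Ch^{p-1}R^{n-p}=C\Big(\frac h{R^{\gamma_*}}\Big)^{p-1}\,.
$$
Take $j$ with $2^{-j}\le R^{\gamma_*}$. For $i\ge j$ we use Lemma \ref{halving} with $I=[0,2^{-i}]$ and $\eps=\eps_i:=\eps_02^{-\kappa(i-j)}$, and we bound the second term on its right-hand side by Lemma \ref{flux}:
$$
e_{k,i+1}\ge(1-c\eps_i)e_{k,i}-\frac{C2^{-i\beta}}{\eps_i}-\frac{C}{\eps_i^{q-1}}\Big(\frac{2^{-i}}{R^{\gamma_*}}\Big)^{p-1}\,.
$$
We fix $\eps_0\in(0,1/2]$, independently of $k$ and $j$, so that $c\sum_{i\ge j}\eps_i\le1/2$. Then $\prod_{i\ge j}(1-c\eps_i)\ge1/2$. By \eqref{kappa} the last two terms decay geometrically in $i$. Iterating and letting $i\to\infty$, we find
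$$
\phi_k\ge\frac12e_{k,j}-C2^{-j\beta}-C\Big(\frac{2^{-j}}{R^{\gamma_*}}\Big)^{p-1}\,.
$$
In view of \eqref{coerc}, this gives
\begin{equation}\label{hopf}
\int_{A_k\cap\{0<u<h\}}|Du|^p\,dx\le Ch\Big[\sigma_k+\Big(\frac h{R_k^{\gamma_*}}\Big)^{p-1}\Big]\qquad\mbox{for all }h=2^{-j}\le R_k^{\gamma_*}\,.
\end{equation}

\emph{Step 3: A logarithmic estimate.} Suppose that \eqref{goal} fails. By \eqref{maxp} there are $\delta\in(0,1)$ and infinitely many $k$ such that
$$\max_{S_{R_k}}u\ge\delta R_k^{\gamma_*}\,,\qquad\min_{S_{R_k}}u\le u(0)=0\,.$$
For such $k$ let $h_0$ be the power of $2$ with $\delta R_k^{\gamma_*}/2<h_0\le\delta R_k^{\gamma_*}$, and put $h_i:=2^{-i}h_0$. For an integer $N\ge1$ define
$$w:=\log\min\{h_0,\max\{u,h_N\}\}\,.$$
Since $S_{R_k}\subset A_k$, we have $\osc_{A_k}w=N\log2$. The annulus $A_k$ is connected because $n\ge2$. So Morrey's inequality and \eqref{hopf} yield
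\begin{align*}
(N\log2)^p&\le cR_k^{p-n}\int_{A_k}|Dw|^p\,dx\le cR_k^{p-n}\sum_{i=0}^{N-1}h_i^{-p}\int_{A_k\cap\{0<u<h_i\}}|Du|^p\,dx\\
&\le C\sum_{i=0}^{N-1}\Big[\sigma_k\Big(\frac{R_k^{\gamma_*}}{h_i}\Big)^{p-1}+1\Big]\le CN\Big[\sigma_k\Big(\frac{2^N}\delta\Big)^{p-1}+1\Big]\,,
\end{align*}
with $C$ independent of $k$ and $N$. Letting $k\to\infty$ and using \eqref{sigmak}, we get $N^{p-1}\le C$ for every $N$. This contradiction proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}\textup{(i)}]
By Proposition \ref{crit} it is enough to check that $u$ is continuous and that \eqref{critcond} holds at every point $x_0$.

Let $p\le n$. Then $q\le q_*$ implies both $q\le p+\alpha$ and \eqref{bs} with $s=1$. Hence $u$ is locally bounded by Theorem \ref{main2}(i), and continuous by Theorem \ref{cont}. Since $\alpha+p-q\ge0$, we have $R^{\alpha+p-q}(\osc_{B_R(x_0)}u)^{q-p}\to0$.

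Let $p>n$. If $a(x_0)>0$ there is nothing to check. If $a(x_0)=0$, then Lemma \ref{decay} and \eqref{balance} give
$$
R_k^\alpha\Big(\frac1{R_k}\osc_{B_{R_k}(x_0)}u\Big)^{q-p}\le\Big(R_k^{-\gamma_*}\osc_{B_{R_k}(x_0)}u\Big)^{q-p}\to0\,.\qedhere
$$
\end{proof}

\section{Counterexamples}\label{exsec}
If $q>q_*$, then either \eqref{bds} holds or \eqref{bs} fails for $s=1$. So Theorem \ref{main1}(ii) follows from the two constructions below.

\subsection{A homogeneous minimizer and Theorem \ref{main3}(ii)}\label{homsec}
We adapt the mechanism of Meyers' example \cite{Me}, in which a coefficient that is homogeneous of degree zero produces a homogeneous solution of degree less than one. Assume \eqref{bds} and set
$$
\theta:=1-\frac\alpha{q-p}\,,\quad\Lambda:=\theta\left[n-1-(1-\theta)(p-1)\right],\quad\kappa:=\frac{n-1-\Lambda}{3(n-1)-\Lambda}\,.
$$
Condition \eqref{bds} means that $\theta\in(0,1)$ and $(1-\theta)(p-1)<n-1$. Hence $0<\Lambda<n-1$ and $0<\kappa<1/3$. It also follows that $(1-\theta)p<n$, by adding $1-\theta<1$ to the last inequality. For $t\in[-1,1]$ let
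$$
g(t):=t-\kappa t^3\,,\qquad W(t):=(1-3\kappa t^2)^{-1-\frac{n-1-\Lambda}{6\kappa}}\,.
$$
Then $W$ is smooth and positive, $g'>0$, and
$$(Wg')'=(n-1-\Lambda)tW\,,\qquad(n-1)tg'-\Lambda g=(n-1-\Lambda)t(1-t^2)\,.$$
Therefore
\begin{equation}\label{ode}
(1-t^2)(Wg')'-(n-1)tWg'+\Lambda Wg=0\,.
\end{equation}
With $t=x_n/|x|$ we define
$$
u(x):=|x|^\theta g(t)\,,\qquad\Phi(x):=K|x|^{(\theta-1)(p-2)}W(t)Du(x)\,,
$$
where $K>0$ is chosen below. In polar coordinates, $\divo\Phi$ equals $K|x|^{(\theta-1)(p-1)-1}$ times the left-hand side of \eqref{ode}, so it vanishes for $x\ne0$. The field $\Phi$ is homogeneous of degree $(\theta-1)(p-1)>1-n$. Hence $\divo\Phi=0$ in the sense of distributions in $B_1$. Since $(1-\theta)p<n$, we also have $Du\in L^p(B_1)$ and $\Phi\in L^{p/(p-1)}(B_1)$.

Next, $|Du|^2=|x|^{2\theta-2}[\theta^2g^2+(1-t^2)(g')^2]$ does not vanish for $x\neq0$. Thus
$$
a(x):=\frac{K|x|^{(\theta-1)(p-2)}W(t)-p|Du|^{p-2}}{q|Du|^{q-2}}\,,\qquad a(0):=0\,,
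$$
is smooth away from the origin, and it is non-negative if $K$ is large. It is homogeneous of degree $(1-\theta)(q-p)=\alpha$, so $a\in C^{0,\alpha}(B_1)$. By construction $\partial H(x,Du)=\Phi$, whence $H(x,Du)\le\langle\Phi,Du\rangle\in L^1(B_1)$.

Let $\varphi\in W^{1,1}(B_1)$ have compact support and let $u+\varphi$ have finite energy. Then $\varphi\in W^{1,p}_0(B_1)$, and convexity gives
$$\mathcal P(u+\varphi,B_1)-\mathcal P(u,B_1)\ge\int_{B_1}\langle\Phi,D\varphi\rangle\,dx=0\,.$$
So $u$ is a local minimizer. It belongs to $C^{0,\theta}(B_1)$, and it is not Lipschitz near the origin because $u(0,x_n)=(1-\kappa)x_n^\theta$ for $x_n>0$. Finally, $q\ge p+\alpha/(1-\gamma)$ is equivalent to $\theta\ge\gamma$. This proves Theorem \ref{main3}(ii). \qed

\subsection{An unbounded minimizer and Theorem \ref{main2}(ii)}
As in the anisotropic examples of Giaquinta \cite{Gia} and Marcellini \cite{M}, the minimizer blows up along a line. Here the role of the anisotropy is played by thin cylindrical shells on which $a>0$. They carry large boundary values into the interior.

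Let $d:=n-1$. Since \eqref{bs} fails, $p<d$ and we can choose $\mu$ with
\begin{equation}\label{mu}
\mu>\frac{p+\alpha}{q-p}\,,\qquad\mu s<d\,,\qquad(\mu+1)p<d\,.
\end{equation}

\emph{Step 1: The data.} Write $x=(x',x_n)$ and $r=|x'|$, and let $\Omega:=\{r<1,\ |x_n|<1\}$. With $r_j:=4^{-j}$ we set
$$
Z:=\{0\}\cup\bigcup_{j\ge0}[r_j/2,r_j]\,,\qquad a(x):=\dist(r,Z)^\alpha\,,
$$
$$
g_j(x):=\int_r^1t^{-\mu-1}\chi_{[r_j/2,r_j]}(t)\,dt\,,\qquad g:=\sum_{j\ge0}g_j\,.
$$
Then $a\in C^{0,\alpha}(\Omega)$ and $a|Dg_j|=0$ a.e., so that
\begin{equation}\label{gj}
\mathcal P(g_j,\Omega)=\int_\Omega|Dg_j|^p\,dx\le Cr_j^{d-(\mu+1)p}\,.
\end{equation}
The gradients $Dg_j$ have disjoint supports. By \eqref{mu}, $g\in W^{1,p}(\Omega)$ and $\mathcal P(g,\Omega)<\infty$. Let $u$ be the minimizer of $\mathcal P$ in $g+W^{1,p}_0(\Omega)$. It exists by the direct method and is unique by strict convexity. It is a local minimizer in the sense of Definition \ref{defmin}, and $u\ge0$ by truncation.

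\emph{Step 2: $u\in L^s(\Omega)$.} Let $\psi(r)>0$ be defined by
$$p\psi^{p-1}+q\dist(r,Z)^\alpha\psi^{q-1}=pr^{-(\mu+1)(p-1)}\,,$$
and put $U(x):=\int_r^1\psi(t)\,dt$. We have $\psi(r)\le r^{-\mu-1}$, with equality on $Z$. Hence $U\in W^{1,p}(\Omega)$ and $g\le U\le r^{-\mu}/\mu$. The field
$$\Phi:=\partial H(x,DU)=-pr^{-(\mu+1)(p-1)}(x'/r,0)$$
belongs to $L^{p/(p-1)}(\Omega)$, so $U$ has finite energy. Since $(\mu+1)(p-1)<d-1$, we have $\divo\Phi\le0$ in the sense of distributions. The function $\varphi:=(u-U)_+$ lies in $W^{1,p}_0(\Omega)$, because $0\le\varphi\le(u-g)_+$. By convexity,
$$\mathcal P(u,\Omega)-\mathcal P(u-\varphi,\Omega)\ge\int_\Omega\langle\Phi,D\varphi\rangle\,dx\ge0\,.$$
Uniqueness gives $\varphi=0$. Thus $0\le u\le r^{-\mu}/\mu$, and $u\in L^s(\Omega)$ by \eqref{mu}.

\emph{Step 3: $u$ is unbounded.} Since $g_j\le g$, the function $\varphi_j:=(g_j-u)_+$ lies in $W^{1,p}_0(\Omega)$. Comparing $u$ with $u+\varphi_j$ and using \eqref{gj}, we get
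$$
\int_{\{u<g_j\}}a(x)|Du|^q\,dx\le\mathcal P(g_j,\Omega)\le Cr_j^{d-(\mu+1)p}\,.
$$
Let $\Sigma_j:=\{x'\in\er^d\colon5r_j/16<|x'|<7r_j/16\}$. On $\Sigma_j\times(-1,1)$ we have $a\ge(r_j/16)^\alpha$ and $g_j=M_j:=(2^\mu-1)r_j^{-\mu}/\mu$. For a.e.\ $x'$ the function $\varphi_j(x',\cdot)$ is absolutely continuous and vanishes at $\pm1$. Therefore
\begin{align*}
\fint_{\Sigma_j}\sup_{|x_n|<1}(M_j-u(x',x_n))_+^q\,dx'&\le Cr_j^{-d-\alpha}\int_{\{u<g_j\}}a(x)|Du|^q\,dx\\
&\le CM_j^q\,r_j^{\mu(q-p)-p-\alpha}\,.
\end{align*}
The last exponent is positive by \eqref{mu}. So, for all large $j$, there is a set $\Sigma_j'\subset\Sigma_j$ of positive measure such that $u\ge M_j/2$ on $\Sigma_j'\times(-1,1)$. Since $M_j\to\infty$ and $r_j\to0$, the function $u$ is essentially unbounded near every point of $\{0\}\times(-1,1)$. This proves Theorem \ref{main2}(ii), and completes the proof of Theorem \ref{main1}. \qed

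\end{document}
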